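\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
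\newcommand{\sr}{\mathsf{r}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sq}{\mathsf{c}}

\begin{document}

\title{Deformation equivalence of smooth projective varieties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm can decide whether two smooth complex projective varieties are deformation equivalent, even when one of the two is fixed.
\end{abstract}

\section{Introduction}

In this paper we show that smooth projective varieties cannot be classified up to deformation by an algorithm. Two smooth complex projective varieties are \emph{algebraically deformation equivalent} if they are joined by a finite chain of smooth projective families over connected varieties. They are \emph{K\"ahler deformation equivalent} if they are joined by a finite chain of proper holomorphic submersions, with K\"ahler fibres, over connected complex spaces.
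We construct a computable collection of smooth projective varieties $X_w$ over $\Q$ such that, for either notion, it is undecidable whether $X_w$ is equivalent to a fixed member $X_1$ (Theorem \ref{thm:main}). All the $X_w$ have the same dimension and the same fundamental group, which is a product of surface groups. The dimension is very large, and we do not treat families with non-K\"ahler fibres.

For varieties with a given embedding in $\PP^M$, the analogous question concerns the connected components of an open subset of a Hilbert scheme, and elimination theory answers it. Any undecidability must therefore come from changes of polarization. Our source for it is the unboundedness of vector bundles of given rank and degree on a curve: when a group acts on such a bundle, the degrees of the pieces can serve as the registers of a machine (Theorem \ref{thm:bundles}). We encode these bundles in blow-ups of projective bundles, and prove that the encoding survives every smooth projective deformation and degeneration (Theorem \ref{thm:rigid}).

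\medskip

\textbf{Earlier work.} The corresponding question for isomorphism was raised by Totaro; see \cite{Poo14}, as well as \cite{Poo11} for a related undecidability theorem and \cite{Yas} for decidable cases. Seidel \cite{Sei08} and McLean \cite{McL} proved undecidability results for open exact symplectic manifolds. Deformation type is finer than diffeomorphism type already for surfaces \cite{Man01}, and deformation spaces can have arbitrarily bad singularities \cite{Vak06}. As far as we know, it was open whether deformation equivalence is decidable.
We use Mihailova's subgroups \cite{Mih58}. We also use Dowling's way of recording a group by points and lines \cite{Dow73}, which K\"uhne and Yashfe \cite{KY22} applied to undecidability for subspace arrangements. Our control of degenerations rests on work of Wi\'sniewski \cite{Wis91b} and Andreatta--Wi\'sniewski \cite{AW93}.

\medskip

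We work over $\C$. Cohomology has rational coefficients unless otherwise stated, and $\PP(V)$ is the bundle of lines in $V$.

\section{Bundles on a curve with an action of a group}

Fix a finitely presented torsion-free group $Q$ with unsolvable word problem \cite{CM99}. By a \emph{word} we mean a word in the generators of $Q$ and their inverses. Let $C$ be the genus $2$ curve $y^2=x(x-1)(x-2)(x-3)(x-4)$.
If $G$ is a group, a \emph{$G$-bundle} on a curve will mean a vector bundle $U$ with a homomorphism $G\to\operatorname{Aut}(U)$. If $\Lambda$ is a ring, a \emph{$\Lambda$-bundle} is a vector bundle $U$ with a ring homomorphism $\Lambda\to\End(U)$. In this section we prove:

\begin{theorem}\label{thm:bundles}
There exist a finitely presented group $G$, an integer $r\geq 2$, and a class of $G$-bundles of rank $r$ on curves of genus $2$, called \emph{admissible}, each with an isomorphism invariant $[U]$, such that:
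\begin{enumerate}
\item tensoring with a line bundle preserves admissibility and the invariant;
\item in a holomorphic family of curves of genus $2$ with $G$-bundles over a disc, if one member is admissible, then all members are admissible and have the same invariant;
\item from a word $w$ one can compute an admissible $G$-bundle $U_w$ on $C$, defined over $\Q$, and $[U_w]=[U_{w'}]$ if and only if $w=w'$ in $Q$;
\item if $w=w'$ in $Q$, then $U_w$ and $U_{w'}$ are joined by a chain of algebraic families of $G$-bundles on $C$ with connected bases.
\end{enumerate}
\end{theorem}

\subsection{A rewriting system}

Let $T$ be a finite set, whose elements we call \emph{types}. We write elements of $\Z^T$ as formal sums of types, and denote by $|m|$ the sum of the coordinates of $m$.

\begin{definition}
A \emph{state} is a pair $(m,D)\in\N^T\times\Z^T$ such that $D(\tau)=0$ whenever $m(\tau)=0$. A \emph{reaction} is a pair $\alpha\leftrightarrow\beta$ of nonzero elements of $\N^T$ with $|\alpha|=|\beta|$. Given a finite set of reactions, we let $\sim$ be the equivalence relation on states generated by the \emph{moves}
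\[
(m+\alpha,\,D+a\alpha)\ \sim\ (m+\beta,\,D+a\beta),
\]
where $\alpha\leftrightarrow\beta$ is one of the reactions, $(m,D)$ is a state, and $a\in\Z$.
\end{definition}

One should think of $m(\tau)$ and $D(\tau)$ as the rank and degree of a vector bundle. Moves preserve $|m|$ and $|D|$.

\begin{lemma}\label{lem:rewriting}
Let $H\subset\SL_k(\Z)$ be finitely generated. There are a finite set of types, a finite set of reactions, and states $x(v)=(m_0,D_v)$ depending computably on $v\in\Z^k$, such that $|D_v|=0$ and
\[
x(v)\sim x(v')\iff v'\in Hv.
\]
\end{lemma}

\begin{proof}
Write the generators of $H$ as products of elementary matrices and their inverses. This gives a finite connected oriented graph with a base vertex $s_0$, in which each edge $\varepsilon$ has a label $(j,i)$ with $1\le i\neq j\le k$, and which has the following property. Let $T_\varepsilon$ be the matrix that adds $v_i$ to $v_j$; let traversing $\varepsilon$ apply $T_\varepsilon$, and traversing it backwards apply $T_\varepsilon^{-1}$. Then the closed paths at $s_0$ give exactly the elements of $H$.

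Call the vertices and the edges \emph{positions}. The types are $\sr_0,\dots,\sr_k$, $\sd$, and one type $\sq_p$ for each position $p$. For each position $p$, and each edge $\varepsilon$ from $s$ to $s'$ with label $(j,i)$, we take the reactions
\begin{align}
5\sq_p+\sd&\leftrightarrow 6\sq_p,\label{r0}\\
6\sq_s+\sr_i+\sd&\leftrightarrow 6\sq_\varepsilon+\sr_i+\sr_j,\label{r1}\\
6\sq_{s'}+\sr_0+\sd&\leftrightarrow 6\sq_\varepsilon+\sr_0+\sr_j.\label{r2}
\end{align}
For a vertex $s$ put
\[
x_s(v)=\Big(6\sq_s+\sum_{l=0}^k\sr_l+3\sd,\ \sum_{l=1}^k v_l(\sr_l-\sd)\Big),\qquad x(v)=x_{s_0}(v).
\]

Suppose that a state has $m(\sq_p)=6$ and $m(\sd)\geq2$. We can apply \eqref{r0} forwards with any $a$, and then backwards with any $b$. This adds $(a-b)(\sq_p-\sd)$ to $D$, so $D(\sq_p)$ can be adjusted at will. Starting from $x_s(v)$, make $D(\sq_s)=6v_i$ and apply \eqref{r1} with $a=v_i$. Then make $D(\sq_\varepsilon)=0$ and apply \eqref{r2} backwards with $a=0$. The result is $x_{s'}(T_\varepsilon v)$. Hence $x(v)\sim x(v')$ whenever $v'\in Hv$.

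For the converse, fix $v$. For a vertex $p$, let $O_p\subset\Z^k$ be the set of images of $v$ under the paths from $s_0$ to $p$. For an edge $p$, let $O_p=O_{s'}$, where $s'$ is its terminal vertex. Call a state \emph{good} if $|m|=k+10$, $D(\sr_0)=0$, and there is a position $p$ such that:
\begin{itemize}
\item $m(\sq_p)\geq5$;
\item $m(\sr_l)=1$ for all $l$, except that $m(\sr_j)=2$ if $p$ is an edge with label $(j,i)$;
\item $(D(\sr_1),\dots,D(\sr_k))\in O_p$.
\end{itemize}
The types other than the $\sr_l$ have total multiplicity at most $9$, so $p$ is unique. Thus a reaction can only be applied to a good state from a side containing $\sq_p$. Reaction \eqref{r0} does not affect the $\sr_l$. In \eqref{r1} we have $m(\sr_i)=1$, which forces $a=D(\sr_i)$; so \eqref{r1} applies $T_\varepsilon^{\pm1}$ to the vector $(D(\sr_l))_{l\ge1}$. In \eqref{r2} we have $m(\sr_0)=1$, which forces $a=0$, and the vector is unchanged. So moves take good states to good states. Since $x(v)$ is good, $x(v)\sim x(v')$ implies $v'\in O_{s_0}=Hv$.
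\end{proof}

Embed the free group on the generators of $Q$ in $\SL_2(\Z)$. Following Mihailova, let $H\subset\SL_4(\Z)$ be the group of block matrices $\diag(u,u')$, where $u,u'$ are words that are equal in $Q$. It is generated by the matrices $\diag(u,u)$ for $u$ a generator and $\diag(u,1)$ for $u$ a relator. Let $H$ act on $M_4(\Z)=\Z^{16}$ by left multiplication. We fix the types and reactions given by Lemma \ref{lem:rewriting}, and set $x_w=x(\diag(w,1))$. Then
\begin{equation}\label{eq:xw}
x_w\sim x_{w'}\iff w=w'\text{ in }Q.
\end{equation}

\subsection{A ring whose bundles realize the moves}

For $z\in\Z^T$ and $\alpha\in\N^T$, let $\diag_\alpha(z)$ be the diagonal matrix in which $z_\tau$ is repeated $\alpha(\tau)$ times. Letting $\varrho=(\alpha\leftrightarrow\beta)$ run over the reactions, define
\[
\Lambda=\Big\{\big(z,(f_\varrho)\big)\in\Z^T\times\prod_\varrho M_{|\alpha|}(\Z[t])\ :\ f_\varrho(0)=\diag_\alpha(z),\ f_\varrho(1)=\diag_\beta(z)\Big\}.
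\]
Let $u_\varrho\in\Lambda$ be the central element with $f_\varrho=t(t-1)$ and all other components zero. The ambient product is a finite module over the noetherian ring generated by the $u_\varrho$. Hence so is $\Lambda$, and $\Lambda$ is a finitely generated ring.

The coordinate $z_\tau$ defines a one-dimensional complex $\Lambda$-module $M_\tau$. For $t\in\C$, the matrix $f_\varrho(t)$ defines a module $M_{\varrho,t}$, and
\[
M_{\varrho,0}=\bigoplus_\tau M_\tau^{\alpha(\tau)},\qquad M_{\varrho,1}=\bigoplus_\tau M_\tau^{\beta(\tau)}.
\]
The finite-dimensional simple modules over $\Lambda_\C=\Lambda\otimes\C$ are the $M_\tau$ and the $M_{\varrho,t}$ with $t\ne0,1$. Indeed, the $u_\varrho$ act on a simple module by scalars. If all of these vanish, then the kernel of $\Lambda_\C\to\C^T$ acts nilpotently, hence trivially. Otherwise the module is defined over some $\Lambda_\C[u_\varrho^{-1}]=M_{|\alpha|}\big(\C[t,\frac1{t(t-1)}]\big)$.

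Let $U$ be a $\Lambda$-bundle on a curve of genus $2$. For $\lambda\in\Lambda$, let $\chi(\lambda)$ be the trace of $\lambda$ on a fibre of $U$, and put
\[
\delta(\lambda)=\tr(\lambda\mid H^0(U))-\tr(\lambda\mid H^1(U))+\chi(\lambda).
\]
Both functions are additive in exact sequences. If $U=M\otimes L$, with $M$ a module of character $\chi_M$ and $L$ a line bundle, then $\chi=\chi_M$ and $\delta=\deg(L)\chi_M$. Every $U$ has a filtration with quotients of this form and $M$ simple. To see this, note that $\Lambda_\C$ acts through a finite-dimensional algebra, filter $U$ by the subbundles killed by the powers of its radical, and refine.

A \emph{shape} is a finite list of entries $(\tau,a)$ or $(\varrho,a)$ with $a\in\Z$. We say that $U$ \emph{has} a given shape if
\begin{equation}\label{eq:shape}
\chi=\sum_k\chi_{M_k},\qquad\delta=\sum_k a_k\chi_{M_k},
\end{equation}
where $M_k=M_\tau$ if the $k$-th entry is $(\tau,a_k)$, and $M_k=M_{\varrho,t_k}$ for some $t_k\in\C$ if it is $(\varrho,a_k)$. We have just seen that every $U$ has a shape. The \emph{state of a shape} is obtained by adding $(\tau,a\tau)$ for each entry $(\tau,a)$, and $(\alpha,a\alpha)$ for each entry $(\alpha\leftrightarrow\beta,a)$.

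\begin{lemma}\label{lem:invariant}
All the shapes of a $\Lambda$-bundle $U$ have equivalent states. The resulting equivalence class $[U]$ is constant in holomorphic families of curves with $\Lambda$-bundles over a disc.
\end{lemma}

\begin{proof}
In \eqref{eq:shape}, decomposing a term $M_{\varrho,0}$ into simple modules does not change the state, and decomposing a term $M_{\varrho,1}$ changes it by a move. Once all the $M_k$ are simple, we use the linear independence of characters. It shows that $\chi$ and $\delta$ determine, for each simple module, the number of its occurrences and the sum of the corresponding $a_k$. These numbers determine the state.

Now consider a family $U_s$. The second statement is local, so we may assume that the family of curves has a section $\sigma$, and that $H^1(U_s(e\sigma))=0$ for some $e$ and all $s$. Then $\chi_s(\lambda)$ and
\[
\delta_s(\lambda)=\tr\big(\lambda\mid H^0(U_s(e\sigma))\big)-(e-1)\chi_s(\lambda)
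\]
are holomorphic in $s$.

For a fixed shape, the right hand sides of \eqref{eq:shape}, evaluated at the elements of $\Lambda$, are polynomials in the $t_k$. The polynomial ring in the $t_k$ is integral over the $\C$-algebra that they generate. Indeed, the values of $\chi$ on the powers of $u_\varrho$ give the power sums of the $t_k(t_k-1)$ belonging to $\varrho$. By lying over, the pairs $(\chi,\delta)$ of this shape are therefore the common zeros of a set of polynomials in the $\chi(\lambda)$ and $\delta(\lambda)$. So the set of $s$ for which $U_s$ has a given shape is analytic. These countably many analytic sets cover the disc, so one of them is the whole disc.
\end{proof}

Let $\infty\in C$ be the point at infinity. To a state $x=(m,D)$ we attach the $\Lambda$-bundle
\[
U(x)=\bigoplus_{m(\tau)>0}M_\tau\otimes\big(\cO_C(D(\tau)\infty)\oplus\cO_C^{m(\tau)-1}\big).
\]
It is defined over $\Q$, has rank $|m|$ and degree $|D|$, and $[U(x)]$ is the class of $x$.

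\begin{lemma}\label{lem:moves}
If $x\sim y$, then $U(x)$ and $U(y)$ are joined by a chain of algebraic families of $\Lambda$-bundles on $C$ with connected bases.
\end{lemma}

\begin{proof}
Two vector bundles on $C$ with the same rank and determinant lie in a family over an affine space, since after a common twist both are extensions of the determinant by a trivial bundle. Hence $U(m+\alpha,D+a\alpha)$ is joined to $U(m,D)\oplus (M_{\varrho,0}\otimes\cO_C(a\infty))$. In the same way $U(m+\beta,D+a\beta)$ is joined to $U(m,D)\oplus (M_{\varrho,1}\otimes\cO_C(a\infty))$. The family $M_{\varrho,t}$ completes the chain.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bundles}}

Let $r=3|m_0|$, and let $E_3(\Lambda)$ be the group generated by the elementary matrices $e_{ij}(\lambda)$. It is finitely generated and contains $\SL_3(\Z)$. By the Hilbert basis theorem, finitely many of its relations imply all the others for matrices in $\GL_r(\C)$. They define a finitely presented group $G$, with a surjection onto $E_3(\Lambda)$ through which every $r$-dimensional representation factors. Thus $G$-bundles of rank $r$ are the same as $E_3(\Lambda)$-bundles of rank $r$.

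Call such a bundle $U$ \emph{admissible} if $r$ divides $\deg U$ and $\SL_3(\Z)$ acts on the fibres by a multiple of the standard representation. Every finite-dimensional complex representation of $\SL_3(\Z)$ has vanishing $H^1$ (see \cite[\S16]{BMS67} and \cite[Chapter IX]{Mar91}). By \cite{Wei64}, every conjugacy class in $\Hom(\SL_3(\Z),\GL_r(\C))$ is therefore open. So admissibility is constant in connected families.

An admissible bundle has the form $U=U'\otimes\C^3$, with $U'=\Hom_{\SL_3(\Z)}(\C^3,U)$. We claim that $U'$ is a $\Lambda$-bundle; this is a standard computation with the Steinberg relations. Let $E_{ij}$ be the matrix units. The element $e_{12}(\lambda)$ commutes with $e_{12}(1)$, $e_{13}(1)$ and $e_{32}(1)$. This forces it to act as $p+qE_{12}$ with $p,q\in\End(U')$ and $p$ invertible. Similarly, $e_{ij}(\lambda)$ acts as $p_{ij}(\lambda)+q_{ij}(\lambda)E_{ij}$. For distinct $i,j,k$ we have
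\[
e_{ij}(\lambda)=[e_{ik}(\lambda),e_{kj}(1)]=[e_{ik}(1),e_{kj}(\lambda)].
\]
These relations show that all $p_{ij}(\lambda)$ are $1$, and then that $q_{ij}(\lambda)=q(\lambda)$ does not depend on $i,j$. We have $q(1)=1$, and the relations $e_{12}(\lambda)e_{12}(\mu)=e_{12}(\lambda+\mu)$ and $[e_{12}(\lambda),e_{23}(\mu)]=e_{13}(\lambda\mu)$ show that $q$ is a ring homomorphism. The construction works in families.

Twist $U$ by a line bundle so that $\deg U'=0$, and define $[U]=[U']$. Twisting by a line bundle of degree zero does not change $\chi$ or $\delta$, so this is well defined and (1) holds. Part (2) follows from Lemma \ref{lem:invariant}. Finally, let $U_w=U(x_w)^{\oplus3}$, with the matrix action of $E_3(\Lambda)$. Then (3) and (4) follow from \eqref{eq:xw} and Lemma \ref{lem:moves}. \qed

\section{Smooth projective varieties}

We now transfer Theorem \ref{thm:bundles} to varieties.

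\begin{theorem}\label{thm:main}
From a word $w$ one can compute equations for a smooth projective variety $X_w$ over $\Q$, whose dimension and topological fundamental group do not depend on $w$, such that:
\begin{enumerate}
\item $X_w$ is K\"ahler deformation equivalent to $X_1$ if and only if it is algebraically deformation equivalent to $X_1$;
\item no algorithm decides, given $w$, whether this is the case.
\end{enumerate}
\end{theorem}

Here $1$ is the empty word. We first describe a class of varieties, which we call towers (\S\ref{sec:towers}), and relate them to $G$-bundles (\S\ref{sec:dictionary}). We then prove Theorem \ref{thm:main} (\S\ref{sec:classes}), using a result on families of towers whose proof is postponed to \S\ref{sec:families}.

\subsection{Construction of the examples}

\subsubsection{Towers}\label{sec:towers}

Let $G$ and $r$ be as in Theorem \ref{thm:bundles}. Fix a finite connected two-dimensional simplicial complex $\Delta$, in which every simplex lies in a triangle, and an isomorphism $\pi_1(\Delta,k_0)\cong G$. Call the vertices and edges of $\Delta$ \emph{points}. A \emph{line} is a set of three points of one of the forms
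\[
\{k,l,kl\}\ \text{ for an edge }kl,\qquad\{kl,lm,km\}\ \text{ for a triangle }klm.
\]
Two distinct lines have at most one point in common, and every point lies on at least two lines. Let $\nu\ge3$ be the number of vertices, and set
\[
n=2\nu r-1,\qquad N=r(n+1).
\]

\begin{definition}\label{def:tower}
Let $I$ be a set of points, and $J$ a set of lines contained in $I$. A \emph{tower} of type $(I,J)$ is a variety $X$ obtained from the following data.
\begin{enumerate}
\item[(T1)] A product $B$ of $N$ curves of genus $2$, a curve $\Gamma\subset B$ projecting isomorphically onto each factor, and a $\PP^n$-bundle $P\to B$.
\item[(T2)] Pairwise disjoint subvarieties $A_i\subset P$ for $i\in I$. Each $A_i$ is a $\PP^{r-1}$-bundle over a connected \'etale double cover of $B$, and each fibre of $A_i\to B$ is a pair of disjoint linear spaces. The Chern classes of the normal bundle of $A_i$ are restrictions of classes in $H^*(P)$.
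\item[(T3)] For $i\in I$, a decomposition $A_i|_\Gamma=A_i^+\sqcup A_i^-$ into two $\PP^{r-1}$-bundles over $\Gamma$. For $j\in J$, a linear $\PP^{2r-1}$-subbundle $L_j\subset P|_\Gamma$, such that $L_j\cap A_i$ equals $A_i^+$ if $i\in j$ and is empty otherwise.
\end{enumerate}
Let $Y$ be the blow-up of $P$ along the $A_i$. We require the strict transforms $Z_j\subset Y$ of the $L_j$, which are smooth, to be pairwise disjoint. Then $X$ is the blow-up of $Y$ along the $Z_j$. The tower is \emph{full} if $I$ and $J$ consist of all points and all lines.
\end{definition}

We have $\dim X=N+n$ and $\pi_1(X)=\pi_1(B)$. For $\kappa\in I\sqcup J$ we denote by $E_\kappa$ the corresponding exceptional divisor, and also its pullbacks. We denote by $e_\kappa$ the class of a line in a fibre of $E_\kappa$ over its centre, and by $\ell$ the class of a line in a fibre of $P\to B$. These curve classes are pulled back numerically to later blow-ups. Put $\xi=-K_{P/B}/(n+1)$.

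The large dimension of $B$ and the double covers in (T2) serve to limit the extremal rays of $X$. Twisting along an \'etale cover of the base is used in \cite{LM20} to eliminate unwanted automorphisms; here it eliminates the projection from a linear centre.

\subsubsection{Towers and $G$-bundles}\label{sec:dictionary}

Consider a full tower. Write $P|_\Gamma=\PP(V)$, $A_i^+=\PP(U_i)$ and $L_j=\PP(W_j)$; the bundle $V$ is determined up to a twist by a line bundle. We index a line by the corresponding edge or triangle.

For an edge $kl$ we have $W_{kl}=U_k\oplus U_l$, and $U_{kl}$ meets neither summand in any fibre. Hence
\[
U_{kl}=\{u-g_{lk}u:u\in U_k\}
\]
for a unique isomorphism $g_{lk}:U_k\to U_l$, and $g_{kl}=g_{lk}^{-1}$.

Let $klm$ be a triangle. In every fibre, $W_{kl}\cap W_{lm}=U_l$. Otherwise $L_{kl}\cap L_{lm}$ would contain a linear space of dimension at least $r$, hence a point outside all the $A_i$, and $Z_{kl}$ would meet $Z_{lm}$. So the sum $U_k+U_l+U_m$ is direct. The inclusion $U_{km}\subset W_{klm}=U_{kl}\oplus U_{lm}$ then reads $g_{mk}=g_{ml}g_{lk}$.

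The $g_{lk}$ thus form a cocycle on $\Delta$, whose holonomy makes $U_{k_0}$ a $G$-bundle on $\Gamma$. We call it \emph{the $G$-bundle of the tower}. It is well defined up to a twist.

\begin{lemma}\label{lem:construction}
Every $G$-bundle $U$ of rank $r$ on $C$ is the $G$-bundle of a full tower $X(U)$. An algebraic family of $G$-bundles on $C$ gives a smooth projective family of varieties $X(U)$.
\end{lemma}

\begin{proof}
Fix a $G$-valued cocycle $(g_{lk})$ on $\Delta$ inducing the chosen isomorphism $\pi_1(\Delta,k_0)\cong G$. Let $W=\bigoplus_kU_k$ be a sum of copies of $U$ indexed by the vertices. Define $U_{kl}$ by the formula above. For a line $j$, let $W_j$ be the sum of the three $U_i$ with $i\in j$; it has rank $2r$ by the cocycle condition.

Consider the supports of vectors in $W$. A nonzero vector of $U_k$ or $U_{kl}$ has support $\{k\}$ or $\{k,l\}$ respectively. A nonzero vector of $W_{klm}$ either has support $\{k,l,m\}$, or lies in one of $U_{kl},U_{lm},U_{km}$. It follows that, in every fibre:
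\begin{itemize}
\item distinct $U_i$ intersect trivially;
\item $W_j\cap U_i=0$ for $i\notin j$;
\item for $j\neq j'$, the intersection $W_j\cap W_{j'}$ is $U_i$ if $j\cap j'=\{i\}$, and is zero if $j\cap j'=\emptyset$.
\end{itemize}

Let $B=C^N$, with projections $p_a$, and let $\Gamma$ be the diagonal. Choose a line bundle $\eta_0$ of order $2$ on $C$, defined over $\Q$, and put $\eta=p_1^*\eta_0\otimes p_2^*\eta_0$. This defines a connected \'etale double cover $\widetilde B\to B$ which is trivial over $\Gamma$. Let
\[
P=\PP\big(p_1^*W\otimes(\cO_B\oplus\eta)\big).
\]
On $\widetilde B$ the bundle $\eta$ is trivialized. We embed the pullback of $\PP(U_i)$ to $\widetilde B$ in $P$ by $u\mapsto(u,u)$, and call the image $A_i$. Its two sheets over a point of $B$ are $\{(u,u)\}$ and $\{(u,-u)\}$. In $K$-theory its normal bundle is $\cO(1)$ tensored with a class pulled back from $B$, so (T2) holds.

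Over $\Gamma$, choose one of the two trivializations of $\eta$, and embed $\PP(U_i)$ and $\PP(W_j)$ by $u\mapsto(u,u)$. This defines $A_i^+$ and $L_j$, and (T3) holds. Two of the $L_j$ are either disjoint or meet exactly in some $A_i^+$, so their strict transforms are disjoint. All of this works in families.
\end{proof}

We set $X_w=X(U_w)$. The data $G$, $\Lambda$, $\Delta$, $\eta$ are fixed once and for all. The variety $X_w$ is obtained from an explicit sum of line bundles over $\Q$ by forming a projective bundle and blowing up explicit subvarieties. So equations for $X_w$ can be computed from $w$.

\subsection{Determination of the deformation classes}\label{sec:classes}

The main geometric input is the following result, which is proved in \S\ref{sec:families}.

\begin{theorem}\label{thm:rigid}
Let $\cX\to S$ be a smooth projective family over a smooth connected curve, and suppose that the fibre $X_o$ is given the structure of a full tower. After replacing $S$ by a smooth connected finite cover, and $o$ by a point above it, the data $B,\Gamma,P,A_i,A_i^\pm,L_j$ extend to smooth families over $S$ which make every fibre a full tower.
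\end{theorem}

\subsubsection{Preliminaries on contractions and on products of curves}

Let $\varphi:\cX\to\cX'$ be the contraction of a $K$-negative extremal ray $R$ on a smooth quasi-projective variety. Let $l(R)$ be its length, that is, the least anticanonical degree of a rational curve in $R$. We use three known results.
\begin{itemize}
\item[(IW)] If $T$ is a component of the exceptional locus and $F\subset T$ is a component of a nontrivial fibre, then $\dim T+\dim F\geq\dim\cX+l(R)-1$ \cite{Ion86,Wis91a}.
\item[(AW)] Suppose that $\varphi$ is birational, that $K+kL$ is $\varphi$-trivial for a $\varphi$-ample line bundle $L$ and an integer $k\ge1$, and that all fibres have dimension at most $k$. Then $\cX'$ is smooth, and $\varphi$ is the blow-up of a smooth subvariety of codimension $k+1$ (\cite{AW93}; see \cite[Theorem 5.1]{AW97}).
\item[(HN)] If all fibres have dimension $d>0$ and $l(R)=d+1$, then $\varphi$ is a $\PP^d$-bundle \cite[Theorem 1.3]{HN13}.
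\end{itemize}
The next lemma is due to Wi\'sniewski \cite{Wis91b}. We include the short proof.

\begin{lemma}\label{lem:wis}
Let $\cX\to S$ be a smooth projective family over a smooth connected curve. The contraction $\varphi$ of a $K$-negative extremal ray of $\overline{NE}(\cX/S)$ contracts a curve in every fibre.
\end{lemma}

\begin{proof}
Otherwise the exceptional locus lies in finitely many fibres. Let $M$ be the pullback under $\varphi$ of an ample class. It is ample on a general fibre, so it satisfies the hard Lefschetz theorem on every fibre. Let $T\subset X_s$ be a component of the exceptional locus, and put $d=\dim X_s$, $t=\dim T$ and $u=\dim\varphi(T)$. By (IW) we have $2t-u\geq d+1$. Hard Lefschetz gives $M^{2t-d}\cdot[T]\neq0$ in $H^*(X_s)$. But $2t-d\geq u+1$ and $M^{u+1}\cdot[T]=0$, a contradiction.
\end{proof}

Let $\Pi$ be the fundamental group of a curve of genus $2$.

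\begin{lemma}\label{lem:product}
Let $M$ be a compact K\"ahler manifold with an isomorphism $\pi_1(M)\cong\Pi^N$. This isomorphism is induced by a holomorphic map $p$ from $M$ to a product of $N$ curves of genus $2$. If $M$ is aspherical, then $p$ is an isomorphism.
\end{lemma}

\begin{proof}
A surjection $\pi_1(M)\to\Pi$ with finitely generated kernel is induced by a holomorphic map onto a curve of genus $2$; this is Catanese's form \cite{Cat03} of the Siu--Beauville theorem. It gives $p$. If $M$ is aspherical, then $p$ is a homotopy equivalence. So $p$ has degree one, and it contracts no curve because a K\"ahler class of $M$ is a pullback. Hence it is an isomorphism.
\end{proof}

We denote by $f_a$ the pullback of the class of a point on the $a$-th factor. Up to sign it depends only on the $a$-th projection $\pi_1(M)\to\Pi$, so the classes $f_a$ are locally constant in families up to sign. The sign is also locally constant, because $f_a$ has positive intersection with the appropriate power of any K\"ahler class.

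\subsubsection{The extremal rays of a tower}

\begin{proposition}\label{prop:rays}
Let $X$ be a tower of type $(I,J)$, and let $R$ be a $K$-negative extremal ray of $X$. If $I=\emptyset$, then $R$ is spanned by $\ell$. Otherwise $R$ is spanned either by $e_j$ with $j\in J$, or by $e_i$ with $i\in I$ lying on no line of $J$. In the last two cases the contraction of $R$ is the evident blow-down to a tower with one centre fewer.
\end{proposition}

\begin{proof}
There are no rational curves on $B$, so all curves in $R$ lie in fibres of $X\to B$. This settles the case $I=\emptyset$. Assume now that $I\neq\emptyset$ and that $R$ is not spanned by any $e_j$.

\medskip

We first show that $E_j\cdot R=0$ for all $j\in J$. Let $Y'\subset X$ be the strict transform of $Y|_\Gamma$; it has dimension $n+1$. By (IW), the curves in $R$ sweep out a locus of dimension at least $(N+n)/2>n+1$. So there is an irreducible curve $D$ in $R$ that is not contained in $Y'$. Let $b\in B$ be its image. If $b\notin\Gamma$, then $D$ misses every $E_j$ and we are done.

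If $b\in\Gamma$, then $D\subset E_j=\PP(N_{Z_j/Y})$ for some $j$, and $D$ misses the other $E_{j'}$. Let $Z_b$ be the fibre of $Z_j$ over $b$. On $Z_b$ we have an exact sequence
\begin{equation}\label{eq:normal}
0\to N_{Z_b/Y_b}\to N_{Z_j/Y}|_{Z_b}\to\cO^{N-1}\to0,
\end{equation}
whose last term comes from $N_{\Gamma/B}$. Since $D\not\subset Y'$, the tautological subbundle $\cO(E_j)|_D$ maps nontrivially to $\cO^{N-1}$. Therefore $a=-E_j\cdot D$ is nonnegative.

The variety $Z_b$ is the blow-up of $\PP^{2r-1}$ along three disjoint linear spaces $\PP^{r-1}$. Its normal bundle in $Y_b$ is a sum of $n+1-2r$ copies of $\cO(1)(-\sum_{i\in j}E_i)$. The first cohomology group of this line bundle is the cokernel of the injective map restricting linear forms to the three subspaces, so it has dimension $3r-2r=r$. Hence
\[
h^1(N_{Z_b/Y_b})=r(n+1-2r)<N-1,
\]
and some nonzero constant section of $\cO^{N-1}$ lifts in \eqref{eq:normal}. The lift vanishes nowhere, so it defines a section $\sigma:Z_b\to E_j$ on which $\cO(E_j)$ is trivial. Let $\overline D$ be the pushforward of $D$ to $Z_b$, which is nonzero. Then $D\equiv\sigma_*\overline D+ae_j$. Since $R$ is extremal and does not contain $e_j$, we get $a=0$.

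\medskip

Thus $R$ is spanned by the pullback of the class $\beta$ of an irreducible curve in a fibre of $Y\to B$, and $K_Y\cdot\beta<0$. Write $\beta=d\ell-\sum_{i\in I}m_ie_i$, where $d\geq0$ and $m_i=E_i\cdot\beta$. The classes $e_i$ and $\ell-2e_i$ are effective on $X$, as one sees in a fibre over a point of $B\setminus\Gamma$: for the second, take a line joining the two sheets of $A_i$. So is $\ell=(\ell-2e_i)+2e_i$.

If some $m_i$ is negative, then the curve lies in $E_i$, the other coefficients vanish, and $\beta=d\ell+|m_i|e_i$. Otherwise, the inequalities
\[
0<-K_Y\cdot\beta=(n+1)d-(n-r)\sum m_i,\qquad 2(n-r)\geq n+1
\]
give $\sum m_i<2d$. In this case
\[
\beta=\sum\frac{m_i}2(\ell-2e_i)+\Big(d-\sum\frac{m_i}2\Big)\ell,
\]
and the coefficient of $\ell$ is positive. In both cases $\beta$ is the sum of an effective class on $X$ and a positive multiple of some $e_i$. Hence $R$ is spanned by $e_i$.

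Finally, suppose that $i\in j\in J$. In a fibre of $E_i\to A_i$ in $Y$ there is a line that meets $Z_j$ and is not contained in it. So $e_i-e_j$ is effective on $X$, and $e_i$ is not extremal.
\end{proof}

\begin{corollary}\label{cor:finite}
A variety has only finitely many structures of full tower, up to isomorphism of the data.
\end{corollary}

\begin{proof}
Given two structures, blow down a centre of the first. This contracts a $K$-negative extremal ray, so by Proposition \ref{prop:rays} it also blows down a centre of the second. Repeating the argument, we find that the two structures have the same bundle $P\to B$ and the same centres, hence the same curve $\Gamma$. They can differ only in the labels of the centres and in the choice of the sheets $A_i^+$.
\end{proof}

\subsubsection{K\"ahler families}

\begin{lemma}\label{lem:kahler}
Consider a proper holomorphic submersion over a disc whose fibres $X_s$ are K\"ahler. If one fibre $X_o$ is a full tower, then all fibres are projective and algebraically deformation equivalent to $X_o$.
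\end{lemma}

\begin{proof}
Lemma \ref{lem:product} gives holomorphic maps $p:X_s\to B_s$, which we may take to be homotopic to $X_o\to B$. Identify $H^*(B_s)$ with its image in $H^*(X_s)$, which is the subring generated by $H^1$. Put
\[
\mathcal N_s=\{x\in H^2(X_s):\ x\cdot y\cdot c_n(X_s)=0\ \text{ for all }y\in H^{2N-2}(B_s)\}.
\]
The degree of $c_n(X_o)$ on a general fibre of $X_o\to B$ is the Euler characteristic of that fibre, which is positive. So $H^2(X_s)=H^2(B_s)\oplus\mathcal N_s$. This is a decomposition of Hodge structures, and it is locally constant in $s$. We have $h^{2,0}(X_s)=h^{2,0}(X_o)=h^{2,0}(B)=h^{2,0}(B_s)$, so $\mathcal N_s$ is of type $(1,1)$ for every $s$. The same is true of the locally constant class $\Theta=\sum f_a$, which is ample on $B_s$.

Fix $s$, and write a K\"ahler class of $X_s$ as $x+y$, with $x\in\mathcal N_s\otimes\mathbb R$ and $y\in H^{1,1}(B_s,\mathbb R)$. For large $e\in\N$, the class $e\Theta-y$ is K\"ahler on $B_s$, so $x+e\Theta$ is K\"ahler on $X_s$. After perturbing $x$ inside $\mathcal N_s\otimes\mathbb R$, we obtain a rational K\"ahler class on $X_s$ that stays of type $(1,1)$ on all fibres. A multiple of it is the class of a line bundle on the family that is relatively very ample near $s$. So near $s$ the family is pulled back from a connected component of the locus of smooth subvarieties in a Hilbert scheme. Since the disc is connected, the lemma follows.
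\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}

Any two points of a connected variety are joined by a chain of images of smooth connected curves, and any two points of a connected complex space by a chain of images of discs. By Theorem \ref{thm:rigid}, every algebraic deformation of a full tower is a full tower. Together with Lemma \ref{lem:kahler}, this proves (1).

Call a full tower admissible if its $G$-bundle $U$ is admissible, and call $[U]$ its invariant. Consider a family of full towers as in Theorem \ref{thm:rigid}, and let $\cG$ be the total space of the curves $\Gamma$ over a disc in $S$. We have $H^2(\cG,\cO)=0$ and $H^3(\cG,\Z)=0$, hence $H^2(\cG,\cO^*)=0$. So the $\PP^n$-bundle over $\cG$ is the projectivization of a vector bundle, and the $G$-bundles of the towers form a holomorphic family. By Theorem \ref{thm:bundles}, admissibility and the invariant are constant along $S$.

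Let $\Sigma\subset Q$ be the set of elements represented by words $w$ such that $X_w$ is deformation equivalent to $X_1$. For such a word, transport the tower structure of $X_w$ along a chain of families. We obtain a structure of admissible full tower on $X_1$ with invariant $[U_w]$. By Corollary \ref{cor:finite} and Theorem \ref{thm:bundles}(3), the set $\Sigma$ is finite. Let $e$ be its cardinality. We claim that
\[
w=1\text{ in }Q\iff X_{w},X_{w^2},\dots,X_{w^e}\text{ are all deformation equivalent to }X_1.
\]
The implication from left to right follows from Theorem \ref{thm:bundles}(4) and Lemma \ref{lem:construction}. Conversely, if $w\neq1$ in $Q$, then $1,w,\dots,w^e$ are distinct because $Q$ is torsion-free, so they cannot all lie in $\Sigma$.

The integer $e$ does not depend on $w$. An algorithm as in (2) would therefore solve the word problem for $Q$, which is impossible. \qed

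\subsection{Towers in families}\label{sec:families}

In this section we prove Theorem \ref{thm:rigid}, in three steps. First we extend the blow-downs of $X_o$ to the whole family. Then we identify the centres indexed by points, and finally those indexed by lines. We make finite base changes of $S$ freely. We compare the cohomology rings of different fibres by parallel transport along a path, which preserves the restrictions of classes on the total space.

\subsubsection{Step 1: the blow-downs extend}

We prove the following statement for a tower $X_o$ of any type, by induction on the number of centres.

\begin{lemma}\label{lem:mmp}
After a finite base change, $\cX\to S$ factors as $\cX\to\cP\to\cB\to S$, where $\cB\to S$ is smooth and projective, $\cP\to\cB$ is a $\PP^n$-bundle, and $\cX\to\cP$ is a sequence of blow-ups with centres $\cZ_\kappa$ that are smooth over $S$. Over $o$ these are the blow-ups defining the tower, in some order in which $i$ precedes $j$ whenever $i\in j$.
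\end{lemma}

\begin{proof}
For each $\kappa$, the maps $H^k(X_o,\cO)\to H^k(X_o,\cO(E_\kappa))$ are isomorphisms, so all cohomology groups of the normal bundle of $E_\kappa$ vanish. Thus the relative Hilbert scheme is \'etale over $S$ at the point $E_\kappa$. After a finite base change, every $E_\kappa$ extends to an effective divisor $\cE_\kappa$ on $\cX$ that is flat over $S$.

Since $K_{X_o}$ is not nef, $\overline{NE}(\cX/S)$ has a $K$-negative extremal ray $R$. Let $\varphi:\cX\to\cX'$ be its contraction. By Lemma \ref{lem:wis}, a supporting divisor of $R$ cuts out a nonzero $K$-negative face of $\overline{NE}(X_o)$. So $R$ is spanned by one of the classes listed in Proposition \ref{prop:rays}. We also note that $R^1\varphi_*\cO=0$, whence $R^1\varphi_*\Z=0$ by the exponential sequence. So classes in $H^1(X_s)$ restrict to zero on the fibres of $\varphi$.

\medskip

Suppose first that $R$ is spanned by $e_\kappa$. Let $\pi:X_o\to X^-$ be the corresponding blow-down, with centre $Z$ of codimension $c$. Then $\varphi$ is birational, $-\cE_\kappa$ is $\varphi$-ample, and the divisors $K-(c-1)\cE_\kappa$ and $\cE_\lambda$ for $\lambda\neq\kappa$ are pulled back from $\cX'$. Let $\mathfrak a\subset H^*(X^-)$ be the ideal generated by $H^1$ and $H^2$. We claim that
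\begin{equation}\label{eq:relation}
E_\kappa^c\in\pi^*\mathfrak a\cdot H^*(X_o).
\end{equation}
It suffices to show that $[Z]\in\mathfrak a$, and that $c_a(N_{Z/X^-})$ is the restriction of a class $\gamma_a\in\mathfrak a$ for each $a\geq1$. Indeed, with $\gamma_0=1$, the key formula for a blow-up gives
\[
E_\kappa\cdot\sum_{a=0}^{c-1}\pi^*\gamma_a\cdot(-E_\kappa)^{c-1-a}=\pi^*[Z].
\]
If $\kappa=i$, then $[Z]$ and the Chern classes come from $H^*(P)$ by (T2), and this ring is generated by $H^1$ and $H^2$. If $\kappa=j$, then $H^*(Z)$ is generated by $H^1(\Gamma)$, $\xi$ and the $E_i$ with $i\in j$. All of these are restricted from $X^-$, which gives the $\gamma_a$. Moreover $2c=2(N+n-2r)>\dim X^-$, so $[Z]$ is divisible by an ample class by the hard Lefschetz theorem. This proves \eqref{eq:relation}.

The space $\pi^*H^2(X^-)$ is spanned by products of classes in $H^1$, by $K-(c-1)E_\kappa$, and by the $E_\lambda$ with $\lambda\ne\kappa$. Transporting \eqref{eq:relation} to $X_s$, we see that $\cE_\kappa^c$ restricts to zero on every fibre of $\varphi$. As $-\cE_\kappa$ is $\varphi$-ample, all fibres have dimension at most $c-1$. By (AW), $\cX'$ is smooth and $\varphi$ is the blow-up of a smooth subvariety $\cZ_\kappa$ of codimension $c$.

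Let $z\in\cZ_\kappa$, and let $t$ be a local parameter of $S$ at its image. At the point of $\varphi^{-1}(z)$ given by a normal vector $v$, the image of $d\varphi$ is $T_z\cZ_\kappa+\C v$. If $dt$ vanished on $T_z\cZ_\kappa$, then, since $c\geq2$, it would vanish on one of these spaces. This contradicts the smoothness of $\cX\to S$. So $\cZ_\kappa$ and $\cX'$ are smooth over $S$. Over $o$, the map $\varphi$ is then a smooth blow-up in codimension $c$. Its exceptional divisor lies in $E_\kappa$ and it contracts the fibres of $\pi$, so it coincides with $\pi$. We conclude by applying the inductive hypothesis to $\cX'$.

\medskip

Suppose now that $X_o=P$, so that $R$ is spanned by $\ell$. The class $K_P^{n+1}$ lies in the ideal generated by $H^1(P)$. As before, all fibres of $\varphi$ have dimension at most $n$. Since $B$ is aspherical, $\pi_2(P)$ is generated by a line. Hence the anticanonical degree of any rational curve in any fibre $X_s$ is divisible by $n+1$, and $l(R)=n+1$. By (IW), the exceptional locus is all of $\cX$ and every fibre has dimension $n$. By (HN), $\varphi$ is a $\PP^n$-bundle. Its base $\cB$ is smooth over $S$ because $\cX$ is.
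\end{proof}

\subsubsection{Step 2: the centres indexed by points}

We return to a full tower $X_o$ and fix $s\in S$. From now on $B$, $P$ and $Z_\kappa$ denote the fibres over $s$ of $\cB$, $\cP$ and $\cZ_\kappa$. The $Z_\kappa$ are smooth and connected, and $B$ is a product of curves of genus $2$ by Lemma \ref{lem:product}. We write $\lambda<\kappa$ if $Z_\lambda$ is blown up before $Z_\kappa$, and $E_\lambda$ for the full preimage of $Z_\lambda$ in later blow-ups. Let $A_i$ and $L_j$ be the images of $Z_i$ and $Z_j$ in $P$, and let $\Gamma_j$ be the image of $L_j$ in $B$.

Intersection numbers do not depend on $s$. This has two consequences.
\begin{itemize}
\item[(a)] The dimensions of the images of $Z_\kappa$ in $P$ and in $B$ are the same as over $o$. So $A_i$ has dimension $N+r-1$ and maps onto $B$, while $L_j$ has dimension $2r$ and $\Gamma_j$ is a curve.
\item[(b)] Let $\lambda<\kappa$. If $\kappa$ is a line and $\lambda\in\kappa$, then $Z_\kappa$ meets $E_\lambda$. In all other cases, $Z_\kappa$ is either disjoint from $E_\lambda$ or contained in it.
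\end{itemize}
For (b), note that the degree of $E_\lambda|_{Z_\kappa}$ with respect to a relatively ample class is positive in the first case, and zero in the others.

\begin{lemma}\label{lem:points}
For every point $i$, the centre $Z_i$ is disjoint from all $E_\lambda$ with $\lambda<i$. The subvarieties $A_i$ satisfy \textup{(T2)}.
\end{lemma}

\begin{proof}
We argue by induction along the order of the blow-ups. Suppose that $Z_i$ meets $E_\lambda$ for some $\lambda<i$; by (b) it is contained in $E_\lambda$. Since $A_i$ maps onto $B$, the index $\lambda$ must be a point $k$. Choose a line $j$ that contains $i$ but not $k$. By (b), $Z_j$ meets $E_i$, which is contained in $E_k$. By (b) again, $Z_j\subset E_k$, and so $L_j\subset A_k|_{\Gamma_j}$. By induction $A_k|_{\Gamma_j}$ has dimension $r$, while $L_j$ has dimension $2r$. This contradiction proves the first statement.

It follows that $Z_i\to A_i$ is an isomorphism, that $A_i$ is disjoint from the images of all earlier centres, and that $E_i$ is the full preimage of $A_i$. This holds for all $s$, so $\cZ_i$ embeds in $\cP$. The pair $(P,A_i)$ and the homotopy class of $A_i\to B$ are therefore topologically the same as over $o$.

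In particular the condition on Chern classes holds, and $A_i\to B$ factors through a connected \'etale double cover $\widetilde B$. Moreover, on $A_i$ the class $\xi^r$ lies in the ideal generated by $H^{>0}(\widetilde B)$, and the product of $\xi^{r-1}$ with the class of a point of $\widetilde B$ has degree one. As $\xi$ is ample on the fibres of $A_i\to\widetilde B$, these have dimension at most $r-1$, hence exactly $r-1$. So this map is flat, and its fibres are Cohen--Macaulay subschemes of $\PP^n$ of degree one. They are therefore linear spaces.
\end{proof}

\subsubsection{Step 3: the centres indexed by lines}

The variety $L_j$ is not contained in any $A_i$, for reasons of dimension. By (b) and the proof of Lemma \ref{lem:points}, it meets $A_i$ if and only if $i\in j$. So the $L_j$ are pairwise distinct. If $Z_j$ were contained in $E_{j'}$ for some line $j'<j$, we would have $L_j=L_{j'}$. Hence $Z_j$ is disjoint from $E_{j'}$. Blow-ups with disjoint centres commute, so we may perform all the blow-ups indexed by points first. Then $X_s$ is the blow-up of $Y=\operatorname{Bl}_{\bigcup A_i}P$ along the pairwise disjoint smooth subvarieties $Z_j$.

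For every $a$ we have $f_a\cdot\xi^{2r-1}\cdot Z_j=1$, as over $o$. This number is the product of three integers: the degree of $Z_j\to L_j$, the degree in $\PP^n$ of a general fibre of $L_j\to\Gamma_j$, and the degree of $\Gamma_j$ over the $a$-th factor of $B$. So all three equal one. It follows that $\Gamma_j$ projects isomorphically onto each factor, that $L_j$ is a linear subbundle of $P|_{\Gamma_j}$, and that $Z_j$ is its strict transform.

The images of $\cZ_j$ in $\cB$ and in $\cP$ are flat over $S$, and their fibres are supported on the smooth varieties $\Gamma_j$ and $L_j$. The same intersection numbers show that these fibres have multiplicity one. By Hironaka's lemma \cite[Theorem III.9.11]{Har77}, both images are smooth over $S$.

In particular each $\Gamma_j$ defines a section of the relative Hilbert scheme of $\cB\to S$. The normal bundle of $\Gamma_j$ in $B$ is $T_{\Gamma_j}^{\oplus(N-1)}$, which has no nonzero sections. So the Hilbert scheme, which is separated over $S$, is unramified along these sections. They agree at $o$, hence everywhere. Thus all the $\Gamma_j$ equal a single curve $\Gamma$, which varies in a smooth family.

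It remains to verify the incidences in (T3). The double cover of $\Gamma$ defined by $A_i$ is trivial over $o$, and therefore over every $s$. After a further finite base change, the decomposition $A_i|_\Gamma=A_i^+\sqcup A_i^-$ extends over $S$. Let $E_i^\pm$ be the corresponding exceptional divisors in $Y|_\Gamma$, and let $j$ be a line containing $i$. The argument for (b) shows that $Z_j$ is disjoint from $E_i^-$, so $L_j\cap A_i^-=\emptyset$. On the other hand,
\[
f_1\cdot\xi^{r-1}\cdot(E_i^+)^r\cdot Z_j=(-1)^{r-1}\neq0,
\]
as one computes over $o$. If $A_i^+$ were not contained in $L_j$, the general fibre of $L_j\cap A_i^+$ over $\Gamma$ would have dimension less than $r-1$. Then $\xi^{r-1}$ would vanish on the intersection of $E_i^+$ with a general fibre of $Z_j\to\Gamma$, and the number above would be zero. Hence $L_j\cap A_i=A_i^+$. So $X_s$ is a full tower, and Theorem \ref{thm:rigid} is proved. \qed

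\begin{thebibliography}{BMS67}

\bibitem[AW93]{AW93} M.~Andreatta and J.~A. Wi\'sniewski. A note on nonvanishing and applications. \emph{Duke Math. J.} 72 (1993), 739--755.

\bibitem[AW97]{AW97} M.~Andreatta and J.~A. Wi\'sniewski. A view on contractions of higher-dimensional varieties. In \emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part 1, 153--183. Amer. Math. Soc., 1997.

\bibitem[BMS67]{BMS67} H.~Bass, J.~Milnor and J.-P. Serre. Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$. \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

\bibitem[Cat03]{Cat03} F.~Catanese. Fibred K\"ahler and quasi-projective groups. \emph{Adv. Geom.}, special issue (2003), S13--S27.

\bibitem[CM99]{CM99} D.~J. Collins and C.~F. Miller III. The word problem in groups of cohomological dimension 2. In \emph{Groups St Andrews 1997 in Bath, I}, 211--218. Cambridge Univ. Press, 1999.

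\bibitem[Dow73]{Dow73} T.~A. Dowling. A class of geometric lattices based on finite groups. \emph{J. Combin. Theory Ser. B} 14 (1973), 61--86.

\bibitem[Har77]{Har77} R.~Hartshorne. \emph{Algebraic geometry}. Springer, 1977.

\bibitem[HN13]{HN13} A.~H\"oring and C.~Novelli. Mori contractions of maximal length. \emph{Publ. Res. Inst. Math. Sci.} 49 (2013), 215--228.

\bibitem[Ion86]{Ion86} P.~Ionescu. Generalized adjunction and applications. \emph{Math. Proc. Cambridge Philos. Soc.} 99 (1986), 457--472.

\bibitem[KY22]{KY22} L.~K\"uhne and G.~Yashfe. Representability of matroids by $c$-arrangements is undecidable. \emph{Israel J. Math.} 252 (2022), 95--147.

\bibitem[LM20]{LM20} D.~Lombardo and A.~Maffei. Abelian varieties as automorphism groups of smooth projective varieties. \emph{Int. Math. Res. Not.} 2020, no.~7, 1942--1956.

\bibitem[Man01]{Man01} M.~Manetti. On the moduli space of diffeomorphic algebraic surfaces. \emph{Invent. Math.} 143 (2001), 29--76.

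\bibitem[Mar91]{Mar91} G.~A. Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[McL]{McL} M.~McLean. Computability and the growth rate of symplectic homology. arXiv:1109.4466.

\bibitem[Mih58]{Mih58} K.~A. Mihailova. The occurrence problem for direct products of groups. \emph{Dokl. Akad. Nauk SSSR} 119 (1958), 1103--1105.

\bibitem[Poo11]{Poo11} B.~Poonen. Automorphisms mapping a point into a subvariety. With an appendix by M.~Aschenbrenner. \emph{J. Algebraic Geom.} 20 (2011), 785--794.

\bibitem[Poo14]{Poo14} B.~Poonen. Undecidable problems: a sampler. In \emph{Interpreting G\"odel}, 211--241. Cambridge Univ. Press, 2014.

\bibitem[Sei08]{Sei08} P.~Seidel. A biased view of symplectic cohomology. In \emph{Current developments in mathematics, 2006}, 211--253. Int. Press, 2008.

\bibitem[Vak06]{Vak06} R.~Vakil. Murphy's law in algebraic geometry: badly-behaved deformation spaces. \emph{Invent. Math.} 164 (2006), 569--590.

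\bibitem[Wei64]{Wei64} A.~Weil. Remarks on the cohomology of groups. \emph{Ann. of Math.} 80 (1964), 149--157.

\bibitem[Wis91a]{Wis91a} J.~A. Wi\'sniewski. On contractions of extremal rays of Fano manifolds. \emph{J. Reine Angew. Math.} 417 (1991), 141--157.

\bibitem[Wis91b]{Wis91b} J.~A. Wi\'sniewski. On deformation of nef values. \emph{Duke Math. J.} 64 (1991), 325--332.

\bibitem[Yas]{Yas} T.~Yasuda. The isomorphism problem of projective schemes and related algorithmic problems. arXiv:2107.09277.

\end{thebibliography}
\end{document}
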